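\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\E{\mathbb E}\def\F{\mathbb F}\def\Q{\mathbb Q}\def\R{\mathbb R}
\def\T{\mathbb T}\def\Z{\mathbb Z}
\def\B{\mathfrak B}\def\bN{{\mathbf N}}
\def\alp{\alpha}\def\bet{\beta}\def\gam{\gamma}\def\del{\delta}
\def\lam{\lambda}\def\tet{\theta}\def\eps{\varepsilon}
\def\le{\leqslant}\def\ge{\geqslant}\def\d{\,{\rm d}}

\begin{document}

\title[On the phases of quadratic Weyl sums]{On the phases of quadratic Weyl sums: Poisson statistics and gaps in short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for $\tet<2/3$ and every large $N$ there is a length $L=N^{\tet+o(1)}$ such that the gaps between the numbers
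$$\alp n^2 \bmod 1\qquad (y<n\le y+L)$$
are asymptotically exponentially distributed for all but a vanishing proportion of the pairs $\alp\in[0,1]$, $y\le N$. This rests on a Poisson limit theorem for random quadratic polynomials, valid for some length in every range $[N,N^{1+o(1)}]$.
\end{abstract}
\maketitle

\section{Introduction}

\noindent A standard heuristic asserts that, away from the major arcs, the terms of a Weyl sum
$$f_{1,k}(\alp_1,\alp_k)=\sum_{n=1}^N e(\alp_1n+\alp_kn^k)$$
behave like independent random variables. Brandes, Parsell, Poulias, Shakan and Vaughan \cite{BPPSV} end their study of these sums by asking how far this can be trusted. The quadratic case, which governs the periodic Schr\"odinger equation, gives grounds for caution. They show that the supremum of $f_{1,2}$ along a typical line of slope one has exponent $3/4$, and the limit law of $N^{-1/2}f_{1,2}$ is not Gaussian (see \cite{Mar}).

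One expects nonetheless that on the finest scale the phases look like independent points. Given $x_1,\ldots,x_N\in\T=\R/\Z$, let $s_1/N,\ldots,s_N/N$ be the gaps between neighbouring points, and put
$$\Delta(x_1,\ldots,x_N)=\sup_{s\ge0}\big|N^{-1}\#\{i:s_i>s\}-e^{-s}\big|.$$
Rudnick and Sarnak \cite{RS} conjectured that $\Delta\to0$ for $x_n=\alp_2n^2$ and almost all $\alp_2$. This is an instance of the prediction of Berry and Tabor \cite{BT} on the spectra of integrable systems.

Most work on the conjecture concerns correlation functions. The pair correlation is understood through \cite{RS,HB,MY,Hil}, there are results on triple correlations at longer scales \cite{TW}, and higher correlations are accessible when the degree is large \cite{LRT}. This route cannot by itself reach the gaps, because correlations of high order diverge in mean, as Sinai \cite{Si88} observed. Rudnick, Sarnak and Zaharescu \cite{RSZ} obtained exponential gaps along a subsequence for certain very well approximable $\alp_2$, which form a null set. The Poisson limit theorems of Sinai \cite{Si91} and Major \cite{Maj} need infinitely many random parameters.

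Our first result establishes the exponential law in almost all short intervals.

\begin{theorem}\label{T1.1}
Let $0<\tet<2/3$. There is a function $L=L(N)=N^{\tet+o(1)}$ such that
$$\lim_{N\to\infty}\frac1N\sum_{y=1}^N\int_0^1\Delta(\alp_2n^2:\ y<n\le y+L)\d\alp_2=0.$$
\end{theorem}

We deduce this from a limit theorem for the phases of $f_{1,2}$. Identify $\alp\in\T^3$ with the polynomial $\alp(n)=\alp_0+\alp_1n+\alp_2n^2$, give $\T^3$ its Haar measure $\mu$, and consider the random set
$$\Xi_N=\{(n/N,\,N(\alp(n)-m)):\ n,m\in\Z\}\subset\R^2.$$

\begin{theorem}\label{T1.2}
There is a set $\mathcal N$ of integers, meeting $[N,N^{1+\del}]$ for each $\del>0$ and all large $N$, with the following property. As $N\to\infty$ in $\mathcal N$, the set $\Xi_N$ converges in law to the Poisson process of unit intensity, and
$$\int_{\T^2}\Delta(\alp_2n^2+\alp_1n:\ 1\le n\le N)\d\alp_1\d\alp_2\to0.$$
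\end{theorem}

\begin{corollary}\label{C1.3}
\begin{enumerate}[(a)]
\item There is a sequence of lengths along which the gaps of $\alp_2n^2+\alp_1n$ modulo one are exponentially distributed for almost all $(\alp_1,\alp_2)$.
\item For every irrational $\alp_2$ one has
$$\lim_{\substack{N\to\infty\\N\in\mathcal N}}\limsup_{X\to\infty}\frac1{X^2}\sum_{y,r\le X}\Delta(\alp_2(y+rn)^2:\ 1\le n\le N)=0.$$
\end{enumerate}
\end{corollary}

These results stop short of the conjecture. We neither reach $\tet=1$ in Theorem~\ref{T1.1} nor obtain all lengths in Theorem~\ref{T1.2}, and the proof does not identify $\mathcal N$.

We argue by contradiction. If $\Xi_M$ is not Poisson, then each point can be detected by averaging over the parabolas through it. Hence two configurations that nearly agree in a box nearly agree in a larger one, and they differ by a displacement that is polynomial in the height. We measure the information in a box by the logarithm of the probability of such agreement. Invariance under adding quadratics shows that information grows faster when the box is lengthened than when it is heightened. Over a long range of scales, however, the two rates must balance.

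Several of these ideas have precedents. Prediction of points appears in work of Papangelou \cite{Pap} and Kallenberg \cite{Kal} on line processes. The comparison of nearby orbits is modelled on Ratner \cite{Rat}, and the balance of rates on Margulis and Tomanov \cite{MT}. The sampling in \S5 is in the spirit of Katz and Trevisan \cite{KT}. Averaging entropy over scales and exploiting submodularity are familiar from \cite{HS} and \cite{BH}. The one deep result that we quote is the square function estimate of Guth, Wang and Zhang \cite{GWZ}.

\textbf{Notation.} We write $\E$ for expectation, and $c$, $C$ for small and large positive constants that may change from line to line. Several auxiliary parameters tend to $0$ or $\infty$ with $N$. We say that one does so \emph{slowly} if its rate is sufficiently slow in terms of the error terms already obtained. Limits in \S\S6--7 are taken along ultrafilters.

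\section{Preliminary Lemmata}

\noindent The values of $\alp$ at any three distinct integers are independent and uniform, and the maps $\alp(X)\mapsto d\alp(r+d'X)$ with integers $r$ and $d,d'\ne0$ preserve $\mu$. For four values we have the following substitute.

\begin{lemma}\label{L2.1}
The system $\sum_{i=1}^4\kappa_im_i^j=0$ $(j=0,1,2)$ has $O(X^{15/4+\eps})$ solutions in integers of modulus at most $X$ with $\kappa\ne0$ and distinct $m_i$.
\end{lemma}
\begin{proof}
No $\kappa_i$ vanishes. At the cost of a factor $X$ we take $m_4=0$. Then $(m_1,m_2,m_3)$ is a zero of a binary form whose discriminant is $\kappa_1\kappa_2\kappa_3\kappa_4$ up to squares. This product is therefore a square, which leaves $O(X^{2+\eps})$ choices for $\kappa$, each with $O(1)$ primitive zeros. Those of height above $X^{1/4}$ have $O(X^{3/4})$ multiples. There are $O(X^{3/4})$ primitive vectors of smaller height, and each has $O(X)$ multiples and allows $O(X)$ values of $\kappa$.
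\end{proof}

Majorising by Fej\'er kernels, we infer that if the arcs $A_i$ have length $O(1/M)$, and possibly depend on $n_1,\ldots,n_4$, then
\begin{equation}\label{2.1}
\sum_{\substack{n_i\ll M\\ \text{distinct}}}\mu\{\alp(n_i)\in A_i\ (1\le i\le4)\}\ll1.
\end{equation}

Fix $\eps_0,\del\in(0,1)$ and a finite set $\Phi$ of smooth compactly supported functions $\R^2\to[0,1]$. Until the end of \S7 we assume, for infinitely many $N$, that every integer $M\in[N,N^{1+\del}]$ satisfies
\begin{equation}\label{2.2}
\max_{\phi\in\Phi}\Big|\E\prod_{z\in\Xi_M}(1-\phi(z))-\exp\Big(-\int\phi\Big)\Big|\ge\eps_0.
\end{equation}
A \emph{scale} is a power of two in $[N^{1+\del/4},N^{1+3\del/4}]$. All constants are uniform in the scale $M$, and what follows applies equally to bounded multiples of scales.

A \emph{detector} of modulus $W\ll1$ is a function $\psi:\Z\times\T\to[0,1]$ of the shape
$$\psi(n,\tet)=\sum_{v\in W^{-1}\Z}\psi_{n\bmod W,\,v\bmod1}\big(n/M,\,M(\tet-v)\big),$$
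where the functions on the right are smooth, with bounded support and bounded derivatives. We put
$$V(\alp)=\prod_n\big(1-\psi(n,\alp(n))\big),\qquad g_n(\tet)=\E(V\mid\alp(n)=\tet)-\E V,$$
and call $g$ the \emph{response}. For $n,n'$ outside the support of $\psi$ with $n\equiv n'\pmod W$, we have
\begin{equation}\label{2.3}
g_n^{(i)}\ll M^i\ \ (i\le2),\qquad g_n-g_{n'}\ll|n-n'|/M,\qquad \|g_n\|_2^2\ll1/M.
\end{equation}
The first two bounds follow on translating $\psi$ and using independence. For the third, a shift by $W$ changes $V$ by $O(1/M)$ in $L^2$. Bessel's inequality thus gives $\sum\|g_n\|_2^2\le1$ and $\sum\|g_{n+W}-g_n\|_2^2\ll M^{-2}$, and we sum by parts.

\begin{lemma}\label{L2.2}
\begin{enumerate}[(a)]
\item There is a detector of modulus $1$, supported in $-M/2\le n\le-cM$, with $|g_0(0)|\gg1$.
\item Fix a prime $\ell$ and $\eta>0$. Let $\pi$ be either a non-trivial translation of $\tet$ by a multiple of $1/\ell$, or a non-trivial shift of the residue class of $n$ modulo $\ell$. There is a detector $\psi$ of modulus $\ell$, supported in $cM\le|n|\le\eta M$ and $\pi$-invariant for $n>0$, such that the responses of $\psi$ and $\psi\circ\pi$ differ by $\gg1$ at $n=\tet=0$. In the first case $\psi$ ignores $n\bmod\ell$, and in the second it is supported on $\tet\ll1/M$.
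\end{enumerate}
\end{lemma}
\begin{proof}
Given detectors $\psi^\pm$, cut the range of $n$ into blocks of length $\rho M$ and replace $\psi^+$ by $\psi^-$ one block at a time, from the left. At each stage $\E V$ changes by
\begin{equation}\label{2.4}
-\sum_{n\in\text{block}}\int(\psi^--\psi^+)(n,\tet)\,(\E V+g_n(\tet))\d\tet+O(\rho^2).
\end{equation}
Here $g$ is the response after the block and its two neighbours have been removed by a smooth cut-off.

Choose $\phi$ from \eqref{2.2} at the length $M/C$. For (a), take $\psi^+=0$ and let $\psi^-$ be given by $\phi$. If every response in \eqref{2.4} were at most $\rho$, the final expectation would be $\exp(-\int\phi)+O(\rho)$. This is false for small $\rho$, and a translation gives (a).

For (b), put $\phi_j(t,y)=\ell^{-j}\phi(t,\ell^{-j}y)$ in the first case and $\phi_j(t,y)=\ell^{-j}\phi(\ell^{-j}t,y)$ in the second. The sum of $\phi_j$ over the points has variance $O(\ell^{-j})$, so the corresponding expectations approach $\exp(-\int\phi)$. Two consecutive ones, with $j\ll1$, therefore differ by $\gg1$. Let $\psi^-$ be $\phi_j$ applied to $\alp(X)$ in the first case and to $\alp(\ell X)$ in the second. Let $\psi^+$ be its average under the powers of $\pi$. Then $\psi^+$ is $\phi_{j+1}$ applied to $\ell\alp(X)$ or to $\alp(X)$, respectively. By \eqref{2.4}, some response is changed by $\gg1$ under a power of $\pi$. Telescoping and translating, we obtain (b).
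\end{proof}

By \eqref{2.3}, these conclusions persist for $|n|\le cM$ and $|\tet|\le c/M$. We call such a range of $n$ a \emph{target}. Moreover, a translate in $\tet$ of the detector in (a) has $|g_n'|\gg M$ on a region of this kind.

\section{Averages over a small prime}

\noindent Let $Q=(\log N)(\log\log N)^{1/4}$, and let $q\in[Q,2Q]$ be prime. In this section probabilities include an average over $q$. A non-zero integer of size $N^{O(1)}$ is divisible by $q$ with probability $o(1)$.

A \emph{label} is an element $\lam=(a,b)$ of $\F_q^2$, and $a$ is its \emph{column}. For $w:\F_q^2\to[0,1]$ put
$$G(w)=\E_f\prod_{a}\big(1-w(a,f(a))\big),$$
where $f$ runs over the polynomials of degree at most $2$ over $\F_q$. Define $R(w;\lam)$ in the same way, but with $f$ passing through $\lam$ and the factor from its column omitted. Define $R(w;\lam,\tilde\lam)$ likewise for labels in distinct columns. With $\|w\|=q^{-1}\sum|w|$, all three functions are $1$-Lipschitz in $w$. Since any three values of $f$ are independent, we also have
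\begin{equation}\label{3.1}
R(w';\lam)-R(w;\lam)=-\frac1q\sum_{\tilde\lam}R(w;\lam,\tilde\lam)(w'-w)(\tilde\lam)+O(\|w'-w\|^2),
\end{equation}
the sum being over the other columns. To a detector and $\bet\in\T^3$ we attach
$$w_\bet(a,b)=1-\prod_{n\equiv a\ (q)}\big(1-\psi(n,\bet(n)-b/q)\big),$$
so that $G(w_\bet)=\E_fV(\bet-f/q)$.

\begin{lemma}\label{L3.1}
Let $n$ lie in the target. The following hold in probability, uniformly in the conditioning.
\begin{enumerate}[(a)]
\item One has $G(w_\bet)=\E V+o(1)$.
\item Given $\bet(n)=b/q+\tet$, one has $R(w_\bet;(n,b))=\E V+g_n(\tet)+o(1)$.
\item Given $\bet(n)=b/q+\tet$ and $\bet(\tilde n)=\tilde b/q+\tilde\tet$ with $\tilde n\ne n$, the number $R(w_\bet;(n,b),(\tilde n,\tilde b))$ is within $o(1)$ of its mean over the circle $\bet+\T\cdot(X-n)(X-\tilde n)$.
\end{enumerate}
\end{lemma}
\begin{proof}
A translation reduces us to $b=\tilde b=0$. The omitted factors, other than those at $n$ and $\tilde n$, are all $1$ with probability $1-O(1/q)$. In each case we are then averaging a bounded function on a torus, with derivatives $N^{O(1)}$, over the $q$-torsion points. This retains only the frequencies divisible by $q$, and Parseval's identity completes the proof.
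\end{proof}

We need a converse to (b), asserting that a large response is caused by a point. Let $V$ come from Lemma~\ref{L2.2}(a), and put $c_0=|g_0(0)|$. Define $U$ by
$$\hat U(\xi)=\chi(\xi_0/M,\xi_1/M^2,\xi_2/M^3)\hat V(\xi),$$
where $\chi:\R^3\to[0,1]$ is smooth, even and compactly supported away from $\xi_0=0$. By \eqref{2.3} we may choose $\chi$ so that $\E(U\mid\bet(n)=\tet)$ is within $c_0/10$ of $g_n(\tet)$ on the target.

For $x=r/s$ in lowest terms write $\bet[x]=s^2\bet_0+rs\bet_1+r^2\bet_2$. Any three of these variables are independent. The part of $U$ with frequencies on the cone $\xi_0\xi_2=\xi_1^2$ is $\sum_xh_x(\bet[x])$, where $x\ll M$ and $h_x$ has degree $O(M/s^2)$. The proof of \eqref{2.3}, applied to each class modulo one, gives
\begin{equation}\label{3.2}
\sum_{x\in\Q/\Z}\sup_{n\in\Z}\|h_{x+n}\|_2^2\ll1/M.
\end{equation}
Delete from each $h_x$ the frequencies divisible by $q$, and put $\eta=10^{-3}$. Let $h_x^\flat$ consist of the terms with $s\le M^\eta$ and coefficient at most $M^{\eta-1}$, and let $h_x^\sharp$ be the remainder.

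\begin{lemma}\label{L3.2}
With sums over $x\equiv a\pmod q$, we have
$$\E\Big|\sum h_x^\sharp\Big|^4\ll q^{-2}\qquad\text{and}\qquad\E\Big|\sum_{x\ne x'}h_x^\flat h_{x'}^\flat\Big|^2\ll q^{-2}.$$
\end{lemma}
\begin{proof}
In the second mean value, the paired terms give $O(q^{-2})$ by \eqref{3.2}. Only quadruples of distinct $x$ remain. We fix their denominators and apply Lemma~\ref{L2.1} with $X\ll M^{1+4\eta}$. Their contribution is $O(M^{23\eta-1/4+\eps})$.

For the first bound we may restrict $\xi_0$ to one dyadic range. Let $U_J$ be the part of the sum with $x$ in an interval $J$. By \eqref{3.2} we have $\|U_J\|_2^2\ll|J|/(qM)$ when $|J|\ge q$. Cut $J$ into $K$ equal intervals $J'$.

Theorem~1.1 of \cite{GWZ} states that $\|\sum F_\omega\|_4\ll_\eps K^\eps\|(\sum|F_\omega|^2)^{1/2}\|_4$ whenever the $\hat F_\omega$ are supported in the $1\times K^{-1}\times K^{-2}$ sectors of a truncated cone in $\R^3$. It applies to the $U_{J'}$ after we map $J$ affinely to $[0,1]$ and multiply by a band-limited weight of arbitrarily large width.

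In these coordinates, a frequency $\zeta$ of $|U_{J'}|^2$ satisfies $\zeta_0x^2-2\zeta_1x+\zeta_2\ll|\zeta|/K$ for $x\in J'$. A given $\zeta\ne0$ thus arises from $O(K^{1/2})$ intervals $J'$, whence
$$\|U_J\|_4^4\le C_\eps K^\eps\Big(\|U_J\|_2^4+K^{1/2}\sum_{J'}\|U_{J'}\|_4^4\Big).$$
Fix $K$ large and iterate down to length $M^{1-\eta}$. The first terms form a geometric series with sum $O(q^{-2})$. What remains is $O(M^{3\eta/5}\sum_J\|U_J\|_4^4)$.

Now an integer vector is a sum of two non-parallel points of the cone, of size $M^{O(1)}$, in $O(M^\eps)$ ways. Indeed, its discriminant is $\kappa_1\kappa_2(r_1s_2-r_2s_1)^2$, where $\kappa_i$ are the multipliers of the primitive vectors. Once these factors are fixed, $(r_1,s_1)$ represents a fixed non-zero integer by a fixed non-degenerate binary form. Each $h_x^\sharp$ has $O(M^{1-2\eta})$ terms, so
$$\sum_J\|U_J\|_4^4\ll M^\eps\sum_J\|U_J\|_2^4+\sum_x\|h_x^\sharp\|_4^4\ll M^{\eps-\eta}+M^{-2\eta}.$$
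This suffices.
\end{proof}

Write $U(\bet;a,b)$ for the mean of $U(\bet-f/q)$ over the $f$ with $f(a)=b$.

\begin{lemma}\label{L3.3}
There is a constant $J_0$ such that, with probability $1-o(1)$, all but $o(q)$ labels have the following property. If $|U(\ell\bet;a,\ell b)|>c_0/4$ for all $1\le\ell\le J_0$, then there are $x=r/s\equiv a\pmod q$ and $\ell_0$, with $x\ll M$ and $1\le s,\ell_0\le J_0$, such that $\ell_0(\bet[x]-s^2b/q)$ is within $O(1/M)$ of an integer.
\end{lemma}
\begin{proof}
The mean $U(\bet;a,b)$ retains the frequencies that are multiples of $(1,a,a^2)$ modulo $q$. Those divisible by $q$ contribute $o(1)$ in probability, independently of the label. Any other frequency off the cone has $q\mid\xi_0\xi_2-\xi_1^2\ne0$ and belongs to one column only. These have total mass $o(1)$, so they contribute more than $c_0/16$ at $o(q)$ labels on average.

By Lemma~\ref{L3.2} and pairwise independence, the three quantities
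$$\sum h_x^\sharp,\qquad\sum_{x\ne x'}h^\flat_xh^\flat_{x'},\qquad\sum_{x\ne x'}(h^\flat_xh^\flat_{x'})^2$$
exceed a given constant at $O(1)$ labels on average. When the last two are small, a large value of $\sum h_x^\flat$ is due to a single term. At all remaining labels, therefore, $|U(\bet;a,b)|>c_0/4$ implies that $\bet[x]-s^2b/q$ lies in $\Theta_x=\{|h_x^\flat|\ge c_0/32\}$ for some $x\equiv a$.

By \eqref{3.2} we have $h_x^\flat\ll1/s$, so $\Theta_x$ is empty unless $s\ll1$. By Bernstein's inequality it is covered by $O(1)$ arcs of length $1/M$. Apply this to each $\ell\bet$. By independence, two different $x$ occur at only $O(1)$ labels on average. Otherwise $\ell(\bet[x]-s^2b/q)\in\Theta_x$ for one $x$ and all $\ell\le J_0$, and two of these multiples lie in the same arc.
\end{proof}

\section{The pairing of nearby configurations}

\noindent Put $W=(J_0!)^3$. A \emph{point} of $\alp$ is a triple $z=(n,b,v)\in\Z\times\F_q\times W^{-1}\Z/\Z$ for which $\alp(n)\equiv b/q+v+u\pmod1$ with $|u|\le N^{-1/2}$. Its label is $(n\bmod q,b)$ and its \emph{colour} is $(n\bmod W,v)$. Given a scale $M$ and $1\le H\le N^{1/4}$, we use the coordinates
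$$t=n/M,\qquad y=Mu,\qquad Y=y/H.$$
Let $\B=\B(M,H)$ be the box $|t|,|Y|\le1$. Everything applies equally to its translates. Put
$$d_\B(\alp,\alp')=\frac1{qH}\sup_\phi\Big|\sum_{z\in\alp}\phi(z)-\sum_{z\in\alp'}\phi(z)\Big|.$$
Here $|\phi|\le1$, and for each label and colour $\phi$ is supported in $\B$ and is $1$-Lipschitz for the metric $H|\del t|+|\del y|$.

By Kantorovich duality there is a partial pairing, preserving labels and colours, of total cost $O(qHd_\B)$. A pair costs its distance and an unpaired point costs its distance from the complement of $\B$, both truncated at $1$.

A \emph{curve} is a real quadratic $P(t)$ with coefficients $O(H)$, and $\alp-P$ stands for $\alp(n)-P(n/M)/M$. We use a bounded family of detectors of modulus $O(1)$. It contains those of Lemma~\ref{L2.2}(a) at length $M/W$, applied to $\ell(\alp-v)(r+WX)$ for $\ell\le J_0$ and all colours $(r,v)$. It contains also those of Step~4 below. We include reflections, and enough translates for the targets to cover $|t|\le10$.

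Call $\alp$ \emph{ordinary} if it has $O(q)$ points with $|t|,|y|\le C$ and if, apart from $o(q)$ exceptional labels carrying $o(q)$ of these points, the following hold. No label is carried by two such points. The conclusion of Lemma~\ref{L3.3} holds. The conclusion of Lemma~\ref{L3.1}(b) holds for all our detectors and all $\alp-P$ with $P\ll1$. As $R$ is Lipschitz, the last condition need only be checked on a net. Thus $\alp$ is ordinary with probability $1-o(1)$.

Write $\langle z,z'\rangle=1+H|t-t'|+|y-y'|$. Call $z$ \emph{isolated} if $\sum\langle z,z'\rangle^{-1}\le\tau$, where the sum is over the other points of $C\B$ with the same label and $\tau\to0$ slowly. This sum has mean $O(1/q)$. Call $\alp$ \emph{regular} at the scale $M$ if, for all dyadic $H\le N^{1/4}$,
\begin{enumerate}[(i)]
\item $C\B$ contains $O(qH)$ points, all but $o(qH)$ of them isolated;
\item all but a proportion $o(1)$ of the curves $P$ make $\alp-P$ ordinary, and the others account for a proportion $o(1)$ of the incidences between points and curves.
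\end{enumerate}
Since $\log N=o(q)$, a union bound over $H$ gives (i) with probability $1-o(1)$. The maximal ergodic theorem gives (ii). We may therefore fix $q$ so that, for all but a proportion $o(1)$ of the scales, $\alp$ is regular with probability $1-o(1)$ and Lemma~\ref{L3.1} holds on average over the conditioning.

From now on $H\ge H_0$, where $H_0\to\infty$ slowly. \emph{Almost all} points means all but $o(qH)$.

\begin{lemma}\label{L4.1}
Let $\alp,\alp'$ be regular, and let $d=d_\B(\alp,\alp')$ be less than a suitable constant. Then almost all points of either configuration in $4\B$ have a partner in the other, with the same label and colour, whose displacement $\del(z)=(\del y,H\del t)$ is $O(d)+o(1)$.
\end{lemma}

By isolation, the pairing is unique apart from $o(qH)$ points.

\begin{proof}
It suffices to treat $(1+c)\B$ and iterate. Let $z$ have coordinates $(t_0,y_0)$ and label $\lam$, with $|t_0|\le1+c_1$ and $|Y_0|\le1+c$. We use the detectors from Lemma~\ref{L2.2}(a) whose supports lie on the side of $z$ facing the origin.

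Let $\mathcal P_z$ consist of the curves that pass within $c$ of $z$ and have $P/H$ close to $Y_0(1-c'(t-t_0)^2)$. These satisfy $|P|\le(1-c)H$ on the supports of the detectors. A given point in such a support is within $O(1)$ of a proportion $O(1/H)$ of $\mathcal P_z$.

Let $qe(P)$ be the cost of the points in these supports that are within $O(1)$ of $P$. Then $e(P)$ has mean $O(d)$ over $\mathcal P_z$. Moreover, for each of these detectors and each bounded perturbation of $P$, we have
\begin{equation}\label{4.1}
R(w_{\alp-P};\lam)-R(w_{\alp'-P};\lam)\ll e(P).
\end{equation}
For almost all $z$, regularity lets us discard those $P$ for which $\lam$ is exceptional for either configuration, or which pass near a non-isolated point with label $\lam$.

\emph{Step 1: a point near the curve.} Suppose that $e(P)$ is small, and that $\alp'$ has no point with label $\lam$ within $O(1)$ of $P$. Up to an error $c_0/10$, the function $U$ is an integral of bounded translates of $V$. By Lemma~\ref{L3.1}(b), the means in Lemma~\ref{L3.3} for $\bet=(\alp-P-v)(r+WX)$ exceed $c_0/2$, where $(r,v)$ is the colour of $z$. By \eqref{4.1}, those for $\alp'$ exceed $c_0/4$. Since $\ell_0s^2\mid W$, that lemma yields a point of $\alp'$ at $n=r+Wx$, with label $\lam$ and within $O(1)$ of $P$. So such a point exists whenever $e(P)$ is small.

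\emph{Step 2: one point for most curves.} A point $z''$ is within $O(1)$ of a proportion $O(\langle z,z''\rangle^{-1})$ of $\mathcal P_z$. Let $z'$ be the isolated point of $\alp'$ with label $\lam$ that is nearest to $z$. The others have $\langle z',z''\rangle\le2\langle z,z''\rangle$, so together they account for a proportion $O(\tau)$. Hence $\langle z,z'\rangle\ll1$. The heights of $z'$ and $z$ above $P$ differ by
$$\del_P(z)=\del y-P'(t_0)\del t+o(1).$$

\emph{Step 3: the displacement is small.} Let $\Gamma(y)$ be the sum of the squared responses at height $y$, over the colour translates of the detector with $\ell=1$. Up to $o(1)$ it is independent of the colour of the point. By \eqref{2.3} it is Lipschitz with bounded integral, and $\Gamma(0)\gg1$. Lemma~\ref{L3.1}(b) and \eqref{4.1} give $\Gamma(y+\del_P)=\Gamma(y)+O(e(P))+o(1)$ on any fixed range. Iterating this identity on a long range contradicts the bound for the integral unless $\del_P$ is small. Thus $|\del(z)|\le c_2$ for any prescribed $c_2>0$, once $d$ is small enough.

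\emph{Step 4: the colours agree.} We recover the colour one prime factor at a time, first that of $n$ and then that of $v$. For these two purposes we apply the detectors of Lemma~\ref{L2.2}(b) to $W\alp(r+mX)$ and to $m(\alp-v)$, where $m\mid W$. We take their supports much shorter than $c_1$, and choose $c_2$ afterwards.

On its outer side such a detector uses only the part of the colour already recovered. On its inner side it uses the next part as well. Inside $\B$ the full colours of partners agree, with $O(qHd)+o(qH)$ exceptions. Hence \eqref{4.1} holds for this detector with an error of mean $O(d+c_2)+o(1)$, provided that its inner side lies in $\B$. By Lemmata~\ref{L2.2}(b) and \ref{L3.1}(b), the next part of the colour agrees for almost all points of the target. The target extends a fixed distance beyond the inner side, so boundedly many repetitions move the conclusion outwards. Each prime factor costs one support length, and we reach $|t|\le1+c_1/2$.

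\emph{Step 5.} Finally, use the detector with $|g_n'|\gg M$. As $\del_P$ is small, \eqref{4.1} gives $\del_P(z)\ll e(P)+o(1)$. The slopes in $\mathcal P_z$ fill an interval of length $\gg H$, and the lemma follows.
\end{proof}

\begin{lemma}\label{L4.2}
In the same circumstances there is a bounded matrix kernel $\mathcal K$, depending on $\alp$ but not on $\alp'$, such that almost all $z\in2\B$ satisfy
\begin{equation}\label{4.2}
\del(z)=\frac1{qH}\sum_{\tilde z\in4\B}\mathcal K(z,\tilde z)\del(\tilde z)+O(d^2)+o(1).
\end{equation}
Here $\del=0$ at the exceptional points.
\end{lemma}
\begin{proof}
Use the detector of Step~5 in \eqref{3.1}. By Lemma~\ref{L3.1}(b) and Taylor's theorem, the left side is $M^{-1}g_n'\del_P(z)$, and $w'-w$ may be replaced by $M^{-1}\partial_\tet\psi\,\del_P(\tilde z)$. The errors are $O(d^2)+o(1)$.

Divide by $M^{-1}g_n'$ and average over $P$. We use smooth weights in the height of $z$ above $P$, in $P'(t_0)/H$ and in $P''/H$. Two choices of the weight on the slope isolate $\del y$ and $H\del t$. In the term belonging to $\tilde z$, replace the slope as a variable by the height of $\tilde z$ above $P$. Since $|\tilde t-t_0|\gg1$, the Jacobian is $O(1/H)$.
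\end{proof}

The operator in \eqref{4.2} has bounded Hilbert--Schmidt norm. It therefore maps the unit ball of $L^2$ into $O(1)$ balls of any fixed radius. Let $\eps$ be a small constant, or let it tend to zero slowly. We conclude that \emph{a set of regular configurations of $d_\B$-diameter $\eps$ is a union of $O(1)$ sets of $d_{2\B}$-diameter $\eps/2$}.

Let $A(\alp)$ and $A'(\alp)$ be balls about $\alp$ for two boxes and two radii that differ by a fixed distortion $L$. Let $\mathcal G$ be any set of configurations that are regular at the scales in between. By iteration, each $\mathcal G\cap A(\alp')$ is a union of $L^{O(1)}$ sets, each contained in $A'(\alp)$ for all its members $\alp$. Fubini's theorem now gives, for every measurable $E$,
\begin{equation}\label{4.3}
\int_{\mathcal G}\frac{\mu(A(\alp)\cap E)}{\mu(A'(\alp)\cap\mathcal G)}\d\alp\ll L^{O(1)}\mu(E).
\end{equation}

Define the \emph{information}
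$$I(M,H,\eps)=-\log\mu\{\alp':d_\B(\alp,\alp')\le\eps\}.$$
It is $O(\log N)$, since $d_\B$ has Lipschitz constant $N^{O(1)}$. By \eqref{4.3}, its differences under fixed distortions have exponential tails on $\mathcal G$. Moreover, deleting a set of measure $o(1)$ from the balls changes it by $o(1)$ in probability.

\section{The information in a box of small height}

\begin{lemma}\label{L5.1}
For all but a proportion $o(1)$ of the scales, one has $I(M,H_0,\eps)=o(\log N)$ with probability $1-o(1)$.
\end{lemma}
\begin{proof}
Choose random sets $\mathcal S_0$, $\mathcal S_1$ of columns, each column being included independently with probability $\rho_0=(\log q)^{-2}$ and $\rho_1=(\log q)^{-1/3}$ respectively.

Let $w_1,w_2$ have disjoint supports, whose column sizes have square sum at most $q\log q$. By Markov's inequality this bound holds with probability $1-o(1)$ for all the weights used below. Since $R$ is affine in each column, for $s_1\le\rho_1$ and $s\le\rho_0$ we have
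$$R(s_1w_1+sw_2;\lam)=\E\,R\big(s_1\rho_1^{-1}w_11_{\mathcal S_1}+s\rho_0^{-1}w_21_{\mathcal S_0};\lam\big).$$
By the bounded differences inequality, the sample gives the left side to within $q^{-1/3}$, for all $\lam,s_1,s$, with probability $1-O(q^{-10})$. The left side is bounded by $1$ on the disc $|s_1-1|\le1$, in which the slit $[0,\rho_1]$ has harmonic measure $\gg\rho_1^2$ from the centre. By the two constants theorem we obtain the following, and likewise for $G$:
\begin{equation}\label{5.1}
\begin{gathered}
w_1|_{\mathcal S_1}\text{ and }w_2|_{\mathcal S_0}\text{ determine }R(w_1+sw_2;\lam)\text{ for }0\le s\le\rho_0\\
\text{to within }\exp(-(\log q)^{1/4}).
\end{gathered}
\end{equation}

Let $w=w_\alp$ for a translate of a detector from Lemma~\ref{L2.2}(a). Let $T$ be the set of labels of the points in a small region on which the response has constant sign and size $\gg1$. Remove from $T$ the $o(q)$ labels in the support of $w$. Put $\eta=\rho_0^m$, and let $m\to\infty$ and then $\vartheta_0\to0$ slowly.

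Start with $E=T\cup\operatorname{supp}w$. At each stage put $w_1=w1_{E^c}$ and $w_2=(w+\vartheta1_T)1_E$, where $\vartheta\in\{0,\vartheta_0\}$. List the labels for which
$$|R(w_1+sw_2;\lam)-G(w_1+sw_2)|>\eta$$
for some $\vartheta$ and some $s\le\rho_0$. By Bessel's inequality the list has $O(q\eta^{-3})$ members, even with $\eta/2$ in place of $\eta$. If it contains more than $\eta q$ labels of $E$, remove them from $E$ and repeat. The process stops after $O(1/\eta)$ stages, and it does not depend on $\mathcal S_0$ or $\mathcal S_1$.

We claim that at the end $|T\cap E|=o(q)$. The function $G(s)=G(w_1+sw_2)$ then satisfies
$$G'(s)=-q^{-1}\sum_\lam w_2(\lam)R(w_1+sw_2;\lam)=-\|w_2\|G(s)+O(\eta)\qquad(0\le s\le\rho_0).$$
Thus $G(s)-G(0)e^{-s\|w_2\|}$ is $O(\eta)$ on $[0,\rho_0]$, and it is bounded on the disc with this diameter. Each fixed derivative at $\rho_0/2$ is therefore $o(1)$. The derivatives of $G$ alternate in sign on $[0,1]$, so its Taylor polynomials bound $G(1)$ alternately above and below. It follows that $G(1)=G(0)e^{-\|w_2\|}+o(1)$. Comparing the two values of $\vartheta$ to first order, we find that
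$$\sum_{\lam\in T\cap E}\big(R(w;\lam)-G(w)\big)=o(q).$$
The claim now follows from Lemma~\ref{L3.1}(a) and (b).

We encode the process. For each label of $T\cup\operatorname{supp}w$ with column in $\mathcal S_0$, record the label, its stage of removal, whether it lies in $T$, and its weight to accuracy $\eta^2$. For each removed label with column in $\mathcal S_1$, record the same data, but specify the label by its position in a list. This is possible by induction on the stage, because \eqref{5.1} recovers from the earlier data a list that contains the true one and has $O(q\eta^{-3})$ members. For the labels in $T$, record also the colour and rounded coordinates of the point.

Do this for $O(H_0)$ regions covering $C\B$. The total number of bits is
$$\ll H_0\big(\rho_0q\log q+\rho_1qm\log\log q\big)=o(\log N).$$
The code contains the $\mathcal S_1$-sample of a set that omits only $o(q)$ points of $C\B$. By \eqref{5.1} it determines $R(w_{\alp-P};\lam)$ to within $o(1)$, for all our detectors, curves and labels.

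By Fubini's theorem we may fix $\mathcal S_0,\mathcal S_1$ so that this holds with probability $1-o(1)$. The proof of Lemma~\ref{L4.1} used closeness only through \eqref{4.1}. Hence two such regular configurations with the same code are at distance $o(1)$. There are $N^{o(1)}$ codes, and the lemma follows.
\end{proof}

\section{Prolegomena to the proof of Theorem~\ref{T1.2}}

\noindent Let $H_1=N^{o(1)}$, the exponent tending to zero slowly, and then let $K\to\infty$ slowly. We choose $\alp$ at random together with parameters
$$M\in[N^{1+\del/3},N^{1+2\del/3}],\quad H\in[H_0,H_1],\quad\eps\in[e^{-2K},e^{-K}],\quad\ell\in[K^{-1},K^{-1/2}].$$
These are independent and logarithmically uniform, with $M,H,\ell$ powers of two. Their law is asymptotically invariant under fixed rescalings. We write $\overline\E$ for the mean of a limit law. For differences of information, \eqref{4.3} shows that this is the limit of the means over the regular configurations. Put
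$$\sigma=\lim\E I(M,H_1,\eps)/\log H_1.$$

\begin{lemma}\label{L6.1}
The number $\sigma$ is finite. For each fixed power of two $L$ we have
\begin{align*}
\overline\E\big(I(M,LH,\eps)-I(M,H,\eps)\big)&=\sigma\log L,\\
\overline\E\big(I(LM,LH,\eps)-I(M,H,\eps)\big)&\le\sigma\log L+O(1).
\end{align*}
In the second line the smaller box is a random one of the $L$ boxes into which the larger is cut.
\end{lemma}
\begin{proof}
Regularity holds for all $H$ at once. Thus finiteness and the first line follow by telescoping in $H$, using \eqref{4.3} and Lemma~\ref{L5.1}. The irregular configurations contribute $o(\log N)$, which is $o(\log H_1)$.

For the second line fix $H/M$, and consider the boxes above the dyadic intervals that contain a random integer. Define $I^*$ like $I$, but require distance at most $\eps$ in all the shorter boxes of this chain with $H\ge1$ as well. Then $I\le I^*\ll\log N$, and $I^*$ increases along the chain.

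The sum of test functions for the two halves of a box is a test function for the box. The distances therefore form a supermartingale as the boxes shrink. By the maximal inequality, with probability at least $1-2e^{-s}$ we have $I^*(M,H,\eps)\le I(M,H,e^{-s}\eps)+1$. Hence $\overline\E(I^*-I)\ll1$ by \eqref{4.3}.

The increments of $I^*$ are non-negative, and along each chain they sum to at most its value at $H=H_1$. The chains that leave the range of $M$ are negligible, because $\log H_1=o(\log N)$. Fatou's lemma completes the proof.
\end{proof}

Cut the $t$-axis into \emph{mesh intervals} of length $\ell$. In the next lemma, errors are measured in mean square on each mesh interval, with $t$ and $Y$ in fixed ranges and with the exceptional points omitted.

\begin{lemma}\label{L6.2}
There is a constant $D$ with the following property. For all but a proportion $o(1)$ of the parameters there is a set $\mathcal G$ of measure $1-o(1)$ such that, whenever $\alp,\alp'\in\mathcal G$ and $d_\B(\alp,\alp')\le K\eps$, one has
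\begin{equation}\label{6.1}
\del y=\sum_{j=0}^Da_j(z)Y^j+o(\eps),\qquad H\del t=\sum_{j=1}^Db_j(z)Y^{j-1}+o(\eps).
\end{equation}
The vector $\mathbf x=(a_j,b_j)$ has the following properties.
\begin{enumerate}[(a)]
\item On each mesh interval, the mean of $\mathbf x\mathbf x^T$ over the points with $Y$ in a fixed interval is independent of that interval, up to $o(\eps^2)$.
\item Up to $o(\eps)$, it is additive under composition of pairings.
\item Under a fixed rescaling, translation or shear of $\B$, it transforms up to $o(\eps)$ as \eqref{6.1} dictates.
\end{enumerate}
\end{lemma}
\begin{proof}
By repeated use of Lemma~\ref{L4.1}, the displacement in $K^3\B$ is $K^{O(1)}\eps$. Apply Lemma~\ref{L4.2} to that box. In its proof, Lemma~\ref{L3.1}(c) lets us replace $R(w;\lam,\tilde\lam)$ by its mean over all curves with the same two relative heights. Up to $o(1)$ in mean, we obtain
$$\mathcal K(z,\tilde z)=\kappa(z,\tilde z)\,\Omega(t,Y/K^3;\tilde t,\tilde Y).$$
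Here $\Omega$ is piecewise smooth, with bounded derivatives in its second argument. The scalar $\kappa$ is bounded, and is unchanged when a curve is subtracted from $\alp$. Expanding $\Omega$ at $Y=0$ to a sufficiently large fixed order defines $\mathbf x$ and gives \eqref{6.1}.

The vector $\mathbf x$ is linear in $\del$. Since $R$ is Lipschitz, the kernels of $\alp$ and $\alp'$ at paired points differ by $K^{O(1)}\eps+o(1)$ in mean. This proves (b).

For (a) it suffices to show that the sums
\begin{equation}\label{6.2}
\frac1{qH}\sum_{z:\ t\in J}\kappa(z,z_1)\kappa(z,z_2)\phi(Y)
\end{equation}
are $o(1)$ in mean over $\alp,z_1,z_2$ and $H$, where $J$ is a fixed short interval and $\phi$ is smooth with integral zero. A linear shear moves $z_1,z_2$ to height zero, and on $J$ it approximately translates $\phi$. Adding multiples of $\varpi(t)=(t-t_1)(t-t_2)$ then preserves both $\kappa$ and the conditional law of $\alp$.

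Count every lift of $u$ to $\R$. The points $y/\varpi(t)$, with weights $q^{-1}\kappa(z,z_1)\kappa(z,z_2)$, form a stationary random measure on $\R$ that does not depend on $H$. By \eqref{2.1} it has locally bounded second moments, on average over $z_1,z_2$. Since $\sum|\hat\phi(H\omega)|^2\ll1$ when $H$ runs over powers of two, the spectral theorem shows that its averages against dilates of $\phi$ have summable mean squares. On short intervals $\varpi$ is nearly constant, and it is bounded away from zero where the weights are non-zero. This proves our assertion about \eqref{6.2}, and (a) follows as $K$ grows slowly.

The same argument applies when the two factors $\kappa$ come from different boxes. Thus (a) holds for the difference of the two coefficient vectors in (c). The corresponding polynomials are $o(\eps)$ in mean square, so their coefficients are too.
\end{proof}

A \emph{shape} $\bN$ is a compactly supported family $\bN(t)$ of positive semidefinite quadratic forms in $\mathbf x$. We require it to be piecewise continuous with dyadic break points, and definite on some interval. Let $\|\alp-\alp'\|_\bN^2$ be the largest mean of $\bN(t)(\mathbf x)$ on a mesh interval. For an interval $J$ put
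$$\nu(J;A,B)=1_J\cdot(A^2a^2+B^2b^2),$$
a form in the variables $(a,b)=(a_j,b_j)$ of one \emph{level} $j$. At level $0$ the variable $b$ is absent.

By Lemmata~\ref{L4.1} and \ref{L6.2}(a), the distance for the box $J\times\{|Y|\le B\}$ is equivalent, with uniform constants and error $o(\eps)$, to that of the shape
\begin{equation}\label{6.3}
\bigoplus_jB^{2j}\nu(J;|J|,1).
\end{equation}
Every shape lies between multiples of two of these. By Lemma~\ref{L4.1}, any two shapes thus give equivalent distances, with constants depending on the shapes. Put
$$I_\bN=-\log\mu\{\alp'\in\mathcal G:\ d_\B(\alp,\alp')\le K\eps,\ \|\alp-\alp'\|_\bN\le\eps\}$$
and $S(\bN)=\overline\E(I_\bN-I(M,H,\eps))$. This is finite by \eqref{4.3}, and it is increasing in $\bN$.

\begin{lemma}\label{L6.3}
The following hold, with errors independent of the shapes and the transformations.
\begin{enumerate}[(a)]
\item $S(e^{2s}\bN)=S(\bN)+\gam s$, where $1\le\gam\ll1$.
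\item If $\bN_0\le\bN_1,\bN_2$, then $S(\bN_1+\bN_2)+S(\bN_0)\le S(\bN_1)+S(\bN_2)+O(1)$.
\item A dyadic rescaling of $t$ or $Y$ changes $S$ by an amount that is independent of the shape, up to $O(1)$. A translation of $t$, or a shear $Y\mapsto Y-p(t)$ with $p$ quadratic, changes $S$ by $O(1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The identity in (a) follows from the invariance of the law of $\eps$, and $\gam\ll1$ by \eqref{4.3}. Translate a ball of radius $\eps$ vertically by $C\eps,2C\eps,\ldots,mC\eps$. By Lemma~\ref{L4.1} the translates are disjoint, apart from negligible irregular parts, and they lie in a ball of radius $O(m\eps)$. Thus $\gam\ge1$.

For (b), let $A_i(\alp)$ be the balls of radius $\eps$ for $\bN_i$ $(i=1,2)$. Let $A_0^*(\alp)$ and $A^*(\alp)$ be the balls of radius $10\eps$ for $\bN_0$ and $\bN_1+\bN_2$. Fix $\alp_1,\alp_2$. By Lemma~\ref{L6.2}(b), the set of $\alp$ with $\alp_i\in A_i(\alp)$ lies in $A^*(\alp)$ for each of its members. Also, $\alp_2$ lies in the $\bN_0$-ball of radius $3\eps$ about $\alp_1$, which lies in $A_0^*(\alp)$. Integrating over $\alp$, $\alp_2$ and $\alp_1$ in turn, we find that
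$$\int_{\mathcal G}\frac{\mu(A_1)\mu(A_2)}{\mu(A_0^*)\mu(A^*)}\d\alp\le1.$$
Jensen's inequality and (a) give (b).

All the transformations in (c) preserve the limit law of the parameters and of $\alp$. By Lemma~\ref{L6.2}(c) they therefore preserve differences of $S$, up to $O(1)$. If a translation or shear adds $h$ to $S$, then its $m$-th power adds $mh+O(m)$. That power is a distortion of size $m^{O(1)}$, so it adds $O(\log m)$ by \eqref{4.3}. Hence $h\ll1$.
\end{proof}

\section{Theorem~\ref{T1.2}: The entropy inequality}

\noindent Let $L$ be a large power of two, and put $J_1=[0,1]$, $J=[0,L]$ and $J'=[L/2,L]$. All shapes below are supported in $J$. The errors $O(1)$ are independent of $L$ and of the shapes.

\begin{lemma}\label{L7.1}
There are increasing functions $F_j$ and constants $\gam_j\ge0$ such that
$$S\Big(\bigoplus_jN_j\Big)=\sum_jF_j(N_j)+O(1),\qquad F_j(e^{2s}N)=F_j(N)+\gam_js+O(1).$$
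\end{lemma}
\begin{proof}
Adding a small enough multiple of a definite form changes $S$ by $O(1)$. We may thus suppose that all forms are uniformly definite on $J$.

Consider the increase in $S$ when the levels from $j$ upwards are multiplied by $e^{2s}$, where $s>0$. Up to $O(1)$, Lemma~\ref{L6.3}(b) shows that it decreases as the lower forms grow. By part (a) we may instead shrink the lower levels, so it increases as the upper forms grow. By parts (a) and (c), it is unchanged when each level $i$ is multiplied by $B^{2i-2j+1}$. For large $B$ this makes the upper forms larger, and the lower forms smaller, than those of any other given shape. The increase is therefore independent of the shape, up to $O(1)$.

The same follows for a single level. This increase is additive in $s$ up to $O(1)$, so it equals $\gam_js+O(1)$.

Now let $N_j\le N_j'\le e^{2s}N_j$. The two successive increases in $S$ are decreasing functions of the other levels, and their sum is constant. Hence each is constant, up to $O(1)$, and the lemma follows.
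\end{proof}

The shear by $p$ substitutes $Y+p$ for $Y$ in \eqref{6.1} and subtracts $p'H\del t$ from $\del y$. It is unipotent and triangular in the levels, and it adds to level $j-1$ the vector
$$T_j(a_j,b_j)=\big(jpa_j-p'b_j,\ (j-1)pb_j\big).$$

\begin{lemma}\label{L7.2}
Let $N\le N'$ be forms of level $j-1$ and let $N_1$ be a form of level $j$, all definite on $J_1$. Then
$$F_{j-1}(N')-F_{j-1}(N)\ge F_j(N_1+N'\circ T_j)-F_j(N_1+N\circ T_j)-O(1).$$
\end{lemma}
\begin{proof}
Let $\bN$ have the form $N'$ at level $j-1$ and $N_1+N\circ T_j$ at level $j$. Give the higher levels rapidly increasing multiples of $\nu(J;1,1)$, and the lower levels rapidly decreasing multiples of $\nu(J_1;1,1)$. Up to a bounded factor, the sheared shape $\bN'$ differs from $\bN$ only in having $N'(\mathbf x_{j-1}+T_j\mathbf x_j)$ in place of $N'(\mathbf x_{j-1})$.

Thus $\bN+\bN'$ is equivalent to $\bN$ with $N_1+N'\circ T_j$ at level $j$. Both $\bN$ and $\bN'$ dominate a fixed multiple of $\bN$ with $N$ at level $j-1$. As $S(\bN')=S(\bN)+O(1)$, the result follows from Lemmata~\ref{L6.3}(b) and \ref{L7.1}.
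\end{proof}

Write $F_j(J;A,B)$ for $F_j(\nu(J;A,B))$. By Lemmata~\ref{L6.3}(c) and \ref{L7.1} there are numbers $\rho_j$ such that, for all $A,B>0$,
\begin{equation}\label{7.1}
F_j(J;LA,B)=F_j(J_1;A,B)+\rho_j\log L+O(1).
\end{equation}
Likewise $F_j(J';A,B)=F_j(J;A,B)+O(1)$, since the differences have constant sign and bounded sum. Define
$$u_j=\lim_{s\to\infty}s^{-1}F_j(J;e^s,1),\qquad v_j=\gam_j-u_j.$$
Both are non-negative. On average over large $s$, multiplying $A=e^s$ by $L$ increases $F_j$ by $u_j\log L+O(1)$, and multiplying $B$ by $L$ increases it by $v_j\log L+O(1)$.

In each relation below we divide by $\log L$ and let $L\to\infty$. First, \eqref{6.3} and Lemmata~\ref{L6.1} and \ref{L6.3}(a) give
\begin{equation}\label{7.2}
\sum_j\rho_j\le\sigma=\sum_jj\gam_j,\qquad\sum_j\gam_j\ge1.
\end{equation}
Since $F_j(J;e^s,1)\ge F_j(J_1;e^s,1)$, it follows from \eqref{7.1} that
\begin{equation}\label{7.3}
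\rho_j\ge u_j.
\end{equation}

Next apply Lemma~\ref{L7.2} with $j\ge2$, $p=t^2$, $N=N_1=\nu(J_1;1,1)$ and $N'=\nu(J;L,1)$. Then $N'\circ T_j\gg L^4\nu(J';L,1)$, so
\begin{equation}\label{7.4}
\rho_{j-1}\ge\rho_j+2\gam_j\qquad(j\ge2).
\end{equation}

Now take $j=1$ and $N=\nu(J_1;1,1)$. With $p=1$, $N'=e^{2s}N$ and $N_1=\nu(J_1;1,1)$, the lemma gives
\begin{equation}\label{7.5}
\gam_0\ge u_1.
\end{equation}

Finally, take $p=t^2$, the same $N$, and $N'=\nu(J;1,1)$. Then
$$F_0(N')-F_0(N)=(\rho_0-\gam_0)\log L+O(1).$$
We have $T_1(a,b)=t^2a-2tb$. With $N_1=\nu(J;e^s,1)$ and $s$ large, we therefore have $N_1+N\circ T_1\ll N_1$ and $N_1+N'\circ T_1\gg\nu(J';e^s,L)$. Alternatively, apply the lemma twice, first with $N_1=\nu(J_1;1,1)$ and then at level $2$ with $N_1=\nu(J;e^s,1)$. Since $T_1T_2(a,b)=2t^4a-4t^3b$, the same comparison holds with $L^3$ in place of $L$. These two applications give
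\begin{equation}\label{7.6}
\rho_0-\gam_0\ge v_1,\qquad\rho_0-\gam_0\ge3v_2.
\end{equation}

Put $\Gamma=\sum_{j\ge2}\gam_j$. By \eqref{7.2},
$$0\ge(\rho_0-\gam_0-v_1)+(\gam_0-u_1)+(\rho_1-2\Gamma)+\sum_{j\ge2}\big(\rho_j-(j-2)\gam_j\big).$$
The first three terms are non-negative by \eqref{7.3}--\eqref{7.6}. By \eqref{7.4}, the last is at least $\frac12\sum_{j\ge2}\rho_j$. Hence all four vanish, and $\rho_2=0$. Thus $\gam_j=0$ for $j\ge3$, and $u_2=0$, so that $v_2=\Gamma$. But then
$$3\Gamma\le\rho_0-\gam_0=v_1,\qquad\gam_0=u_1\le\rho_1=2\Gamma.$$

One more application of Lemma~\ref{L7.2}, with $j=1$, $p=t$, $N'=L^2N$ and $N_1=\nu(J_1;e^s,1)$, gives $v_1\le\gam_0$. Hence $3\Gamma\le2\Gamma$, and every $\gam_j$ vanishes. This contradicts \eqref{7.2}, and so the hypothesis \eqref{2.2} is false.

\section{Deduction of the theorems}

\begin{proof}[Proof of Theorem~\ref{T1.2}]
We have shown that for all $\Phi,\eps_0,\del$ and all large $N$, some $M\in[N,N^{1+\del}]$ violates \eqref{2.2}. Let $\Phi$ exhaust a countable dense family while $\eps_0,\del\to0$. A diagonal argument gives a set $\mathcal N$ along which the generating functionals converge to that of the Poisson process. This is convergence in law.

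For $N$ points of $\T$ put $Z(s)=N^{-1}\sum_i\max(s_i-s,0)$. This is the measure of the set of $\tet$ for which $[\tet,\tet+s/N]$ contains no point. It is convex, with right derivative $-N^{-1}\#\{i:s_i>s\}$. Hence $\Delta\to0$ as soon as $Z(s)\to e^{-s}$ for all rational $s\ge0$.

For the points $\alp(n)$, the number $Z(s)$ is the mean over $\alp_0$ of the proportion of $y\in[0,R]$ for which $\Xi_N$ misses $(0,1]\times[y,y+s]$. For the Poisson process this proportion is $e^{-s}+O_s(R^{-1/2})$ in mean. Letting $N\to\infty$ in $\mathcal N$ and then $R\to\infty$, we obtain
\begin{equation}\label{8.1}
\int_{\T^2}|Z(s)-e^{-s}|\d\alp_1\d\alp_2\to0.
\end{equation}
The statement about $\Delta$ follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.1}]
Choose $L=N^{\tet+o(1)}$ in $\mathcal N$. Let $F(\alp_1,\alp_2)$ be the integrand in \eqref{8.1} for the length $L$. It suffices to show that the mean of $F(2y\alp_2,\alp_2)$ over $y\le N$ and $\alp_2$ tends to zero.

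The function $F$ is bounded by $1$, and has Lipschitz constants $O(L^2)$ and $O(L^3)$ in its two variables. It is thus uniformly within $\eps$ of a bounded trigonometric polynomial of degrees $O_\eps(L^2)$ and $O_\eps(L^3)$. A non-zero frequency $(h_1,h_2)$ has mean $1/N$ if $h_2=-2yh_1$ for some $y\le N$, and mean zero otherwise. There are $O_\eps(L^3\log N)$ frequencies of the first kind. By Cauchy's inequality they contribute $O_\eps(N^{-1}(L^3\log N)^{1/2})=o(1)$. The zero frequency is handled by \eqref{8.1}.
\end{proof}

Part (a) of Corollary~\ref{C1.3} follows on passing to a subsequence. Part (b) follows from \eqref{8.1}, because $Z(s)$ is continuous and, by Weyl's theorem, the pairs $(2yr\alp_2,r^2\alp_2)$ are equidistributed in $\T^2$.

\section{Concluding Remarks}

\noindent The quadratic term is decisive in \eqref{7.4}. With linear shears alone the coefficient $2$ would be $1$, and the two rates could balance. This is as it should be, since the points of a linear polynomial form a lattice and have at most three distinct gaps.

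The hypothesis \eqref{2.2} is needed on a whole range of scales chiefly for the second part of Lemma~\ref{L6.1}. Sections~4 and 5 use it only at boundedly many neighbouring scales. To obtain all lengths in Theorem~\ref{T1.2}, one would have to exclude the rigid structure of Lemma~\ref{L6.2} at a single scale, and we do not know how to do this.

\end{document}
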